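\documentclass[reqno]{amsproc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}

\begin{document}

\title[Orientations modulo five]
{Orientations modulo five and the remaining cases of Jaeger's
circular flow conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a $9$-edge-connected graph that has no orientation in
which in-degree and out-degree agree modulo $5$ at every vertex. This
disproves Jaeger's circular flow conjecture for $p=2$, the case that
would have implied Tutte's Five-Flow Conjecture. The construction gives
a $(4p+1)$-edge-connected graph without a modulo $(2p+1)$-orientation
for every $p\ge2$. Together with a recent theorem of Jafari and of
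Naserasr, it shows that the edge-connectivity needed to force such an
orientation is exactly $4p+2$ for all $p\ge2$, so that Tutte's
Three-Flow Conjecture is the only case left. At edge-connectivity $4p+1$
the existence problem is NP-complete.
\end{abstract}

\maketitle

\section{Introduction}

Tutte \cite{Tutte} conjectured that the flow polynomial $\varphi(G,t)$
of a bridgeless graph is positive at $t=5$, and later that it is
positive at $t=3$ when $G$ is $4$-edge-connected. Jaeger
\cite{Jaeger1,Jaeger2} placed both problems in one family. He
conjectured that every $4p$-edge-connected graph has an orientation
whose in-degree and out-degree are congruent modulo $2p+1$ at each
vertex; equivalently, that it has a circular $(2+1/p)$-flow. The case
$p=1$ is the Three-Flow Conjecture. The case $p=2$ implies the Five-Flow
Conjecture, and for this it would be enough to treat $9$-edge-connected
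graphs. Thomassen \cite{Thomassen} proved that a sufficiently large
edge-connectivity forces such an orientation, and Lov\'asz, Thomassen, Wu
and Zhang \cite{LTWZ} showed that $6p$ is enough. Han, Li, Wu and Zhang
\cite{HLWZ} then found $4p$-edge-connected counterexamples for $p\ge3$,
and $(4p+1)$-edge-connected ones for $p\ge5$. Recently Jafari
\cite{Jafari1} and Naserasr \cite{Naserasr} proved that
\begin{equation}\label{upper}
\text{every $(4p+2)$-edge-connected graph has a modulo
$(2p+1)$-orientation.}
\end{equation}
These results leave open the two cases that are tied to Tutte's
conjectures, $p=1$ and $p=2$; see also \cite{GIL}. The purpose of this
paper is to settle $p=2$, and to find the exact threshold for every
$p\ge2$.

All graphs are finite and loopless, and parallel edges are allowed. For a
graph $G=(V,E)$ and $U\subseteq V$, let $d_G(U)$ be the number of edges
with exactly one end in $U$; these edges are said to {\em leave} $U$. For
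an orientation $\rho$ of $G$, let $\partial\rho(v)$ be the out-degree of
$v$ minus its in-degree. We call $\rho$ a {\em modulo $q$-orientation} if
$\partial\rho(v)\equiv0\pmod q$ for all $v\in V$.

Chen and Stanley \cite{ChenStanley} call two orientations {\em Eulerian
equivalent} if they differ on a directed Eulerian subgraph, and they
expand $\varphi(G,t)$ as a sum of Ehrhart polynomials indexed by the
totally cyclic classes. Two orientations $\rho,\sigma$ are equivalent
exactly when $\partial\rho=\partial\sigma$. The classes can therefore be
viewed as lattice points in the zonotope of $G$, and Jaeger's question is
whether one of these points belongs to the subgroup $q\Z^V$ for $q=2p+1$.
Our main result is the following.

\begin{thm}\label{Main}
Let $p\ge2$ be an integer.
\begin{enumerate}
\item[(a)] There is a $(4p+1)$-edge-connected graph with no modulo
$(2p+1)$-orientation. In particular, there is a $9$-edge-connected graph
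on $424$ vertices with no modulo $5$-orientation.

\item[(b)] Infinitely many $(4p+1)$-edge-connected graphs with no modulo
$(2p+1)$-orientation are simple and $(4p+1)$-regular.
\end{enumerate}
\end{thm}

The theorem is new for $p=2,3,4$, and for $p=2$ no $8$-edge-connected
example was known. It refutes the modulo $5$ case of Jaeger's conjecture
and also its weaker variants: Zhang's version for odd-edge-connectivity
$4p+1$ \cite{Zhang}, and the version for $(4p+1)$-edge-connected graphs
that is contained in a conjecture of Lai \cite{Lai}. Part (b) may be
compared with the fact that a random $(4p+1)$-regular graph does have a
modulo $(2p+1)$-orientation with probability tending to one
\cite{Jafari2}.

Let $j(p)$ be the least integer $k$ such that every $k$-edge-connected
graph has a modulo $(2p+1)$-orientation. The results quoted above give
$j(2)\in\{8,9,10\}$, $j(3)\in\{13,14\}$ and $j(4)\in\{17,18\}$. Combining
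Theorem~\ref{Main} with \eqref{upper}, we obtain the exact values. This is
the only place where \eqref{upper} is used.

\begin{cor}\label{Threshold}
$j(p)=4p+2$ for every $p\ge2$.
\end{cor}

Our second result says that just below the threshold, edge-connectivity
places no restriction at all on the set of modulo orientations.

\begin{thm}\label{Extension}
Let $p\ge2$ be fixed.
\begin{enumerate}
\item[(a)] Every graph $F$ is a subgraph of a $(4p+1)$-edge-connected
graph $G$, with $O(|V(F)|)$ additional vertices and edges, such that the
restrictions to $F$ of the modulo $(2p+1)$-orientations of $G$ are
precisely the modulo $(2p+1)$-orientations of $F$.

\item[(b)] It is NP-complete to decide whether a given
$(4p+1)$-edge-connected graph has a modulo $(2p+1)$-orientation.
\end{enumerate}
\end{thm}

The building blocks of the proof of Theorem~\ref{Main} come from Han, Li,
Wu and Zhang \cite{HLWZ}. They are a complete graph with added triangles,
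a pair of adjacent vertices of degree $2p+1$ (called twins below), a
$2$-sum, and an odd wheel; the wheel is dual to an earlier example of
DeVos, see \cite{BKKW}. Used as in \cite{HLWZ}, these blocks meet two
difficulties. The complete graph has $p+3$ vertices of degree $4p-1$,
while the twins can raise the degrees of at most $2p$ vertices; for $p=2$
one vertex is left over. Moreover, the twins are surrounded by a cut of
only $4p$ edges. We overcome the first difficulty by arranging $p$
imperfect copies on a wheel and letting a second pair of twins repair all
of them at once. We overcome the second by gluing along one twin and one
other vertex. Theorem~\ref{Extension} is in the spirit of the arguments of
Kochol \cite{Kochol1} and of Esperet et al.\ \cite{EJLT}, in which a
single counterexample to a flow conjecture yields NP-completeness.

\section{Transmission sets and obstructions}

From now on $p\ge2$ and $q=2p+1$. A graph with no modulo $q$-orientation
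is called an {\em obstruction}. A {\em bundle of size $m$} is a set of $m$
parallel edges.

Let $N$ be a graph with two distinct vertices $x,y$, its {\em terminals}.
An orientation $\rho$ of $N$ is {\em admissible} if
$\partial\rho(v)\equiv0\pmod q$ for all $v\ne x,y$. In this case
$\partial\rho(y)\equiv-\partial\rho(x)$, and we say that $\rho$ {\em
transmits} the residue of $\partial\rho(x)$. The {\em transmission set}
$A(N)\subseteq\Z/q\Z$ consists of all residues transmitted by admissible
orientations. Reversing all edges shows that $A(N)=-A(N)$. The graph $N$
is an obstruction if and only if $0\notin A(N)$. A bundle of size $m$
between $x$ and $y$ has the transmission set
\[
A_m:=\{-m,\,-m+2,\,\ldots,\,m-2,\,m\}\pmod q .
\]

\begin{lemma}\label{Bundle}
For $0\le m\le q-2$, the group $\Z/q\Z$ is the disjoint union of $A_m$ and
$A_{q-2-m}$. In particular, $A_{q-2}$ is the set of all nonzero residues,
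and a bundle of size $q-2$ is an obstruction.
\end{lemma}
\begin{proof}
Adding $q$ to the listed elements of $A_{q-2-m}$ gives
$m+2,m+4,\ldots,2q-2-m$. Together with the listed elements of $A_m$, these
form an arithmetic progression with $q$ terms and difference $2$. Since
$q$ is odd, it contains every residue once.
\end{proof}

The case $m=q-2$ of the next lemma is the $2$-sum of \cite{HLWZ}.

\begin{lemma}\label{Splice}
Let $0\le m\le q-2$. Let $M$ and $N$ be disjoint obstructions, where $M$
contains a bundle of size $m$ between $u$ and $v$, and $N$ contains a
bundle of size $q-2-m$ between $x$ and $y$. Delete both bundles, and
identify $u$ with $x$ and $v$ with $y$. Then the resulting graph is an
obstruction.
\end{lemma}
\begin{proof}
Let $N'$ be $N$ without its bundle, with terminals $x,y$. If $A(N')$
contained some $a\in A_{q-2-m}$, then we could orient the deleted bundle so
that it transmits $-a$, and obtain a modulo $q$-orientation of $N$. Hence
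$A(N')\subseteq A_m$ by Lemma~\ref{Bundle}.

A modulo $q$-orientation of the new graph restricts to an admissible
orientation of $N'$. The residue that it transmits can also be transmitted
by the bundle of size $m$. Exchanging $N'$ for this oriented bundle gives
a modulo $q$-orientation of $M$, which is impossible.
\end{proof}

In the situation of Lemma~\ref{Splice} we say that the bundle of $M$ is
{\em replaced} by $N'$.

Let $(u_1,\ldots,u_{2p})$ be a list of vertices of a graph $M$, with
repetitions allowed. To {\em add twins} along this list means to add two
new vertices $z,z'$, one edge $zz'$, and the two edges $zu_i$, $z'u_i$ for
each $1\le i\le 2p$.

\begin{lemma}\label{Twins}
Let $M^+$ be obtained from $M$ by adding twins $z,z'$.
\begin{enumerate}
\item[(a)] If $M$ is an obstruction, then so is $M^+$.
\item[(b)] If $U$ contains exactly one of $z,z'$, then
$d_{M^+}(U)\ge2p+1$.
\end{enumerate}
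\end{lemma}
\begin{proof}
(a) Each twin has the odd degree $q$. In a modulo $q$-orientation it is
therefore a source or a sink. As the twins are adjacent, one is a source
and the other is a sink. So for each $i$, one of the edges $zu_i$, $z'u_i$
enters $u_i$ and the other leaves it. The restriction to $M$ is then a
modulo $q$-orientation.

(b) The edge $zz'$ and the paths $zu_iz'$ are $2p+1$ edge-disjoint paths
between the twins.
\end{proof}

For $k\ge3$, the {\em wheel} $W_k$ has a {\em hub} $y$ and {\em rim
vertices} $c_1,\ldots,c_k$, indexed modulo $k$. Each $c_j$ is joined to $y$
by a single edge, called a {\em spoke}, and to $c_{j+1}$ by a bundle of
size $q-2=2p-1$.

\begin{lemma}\label{Wheel}
If $k$ is odd, then $W_k$ is an obstruction.
\end{lemma}
\begin{proof}
Suppose that $W_k$ has a modulo $q$-orientation. By Lemma~\ref{Bundle},
the bundle from $c_j$ to $c_{j+1}$ transmits a nonzero residue; let
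$x_j\in\{1,\ldots,q-1\}$ represent it. The condition at $c_{j+1}$ reads
$x_{j+1}-x_j\equiv\pm1\pmod q$. Since $|x_{j+1}-x_j|\le q-2$, we have
$x_{j+1}-x_j=\pm1$. Thus the parity of $x_j$ alternates around a cycle of
odd length, a contradiction.
\end{proof}

\section{Repairing several cliques at once}

Let $K$ be the graph obtained from the complete graph on a set $C$ of $4p$
vertices by adding, as new parallel edges, $p-1$ vertex-disjoint
triangles. There are $p+3$ vertices that lie on none of the added
triangles; call them $r,u_1,\ldots,u_{p+2}$. Let $R$ be obtained from $K$
by adding twins $z,z'$ along the list
\[
(u_1,\ldots,u_{p+2},\underbrace{r,\ldots,r}_{p-2}).
\]
When $p=2$, the vertex $r$ is not adjacent to the twins and has degree
$7$.

\begin{lemma}\label{LemR}
The graph $R$ is an obstruction. Every nonempty $U\subseteq C$ satisfies
$d_R(U)\ge4p-1$, and $d_R(U)\ge4p+1$ unless $U=\{r\}$ or $U=C$.
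\end{lemma}
\begin{proof}
Every vertex of $K$ has degree $4p-1$ or $4p+1$, an odd number less than
$3q$. In a modulo $q$-orientation $\rho$ of $K$ we would have
$\partial\rho(v)=\pm q$ for all $v$. The set $S$ of vertices with
$\partial\rho(v)=q$ would have $2p$ elements, and so
$d_K(S)\ge2pq=4p^2+2p$. However, a triangle has at most two edges in any
cut, whence $d_K(S)\le4p^2+2(p-1)$. Thus $K$ is an obstruction, and so is
$R$ by Lemma~\ref{Twins}(a).

The vertex $r$ has degree at least $4p-1$. Every other vertex of $C$ lies
on an added triangle or is adjacent to both twins, so it has degree
$4p+1$. If $2\le|U|\le4p-2$, then the complete graph alone gives
$d_R(U)\ge2(4p-2)\ge4p+1$. If $|U|=4p-1$, then $U$ contains some $u_j$,
and $d_R(U)\ge(4p-1)+2$. Finally, $d_R(C)=4p$.
\end{proof}

Take the wheel $W_{2p+1}$ with hub $y$. For $1\le i\le p$, replace the
bundle between $c_{2i-1}$ and $c_{2i}$ by a copy $R_i$ of $R$, with the
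twins of $R_i$ as terminals. No edge of $R_i$ is deleted here, since the
replaced bundle has size $q-2$. Write $C_i$ and $r_i$ for the copies of
$C$ and $r$, and call the resulting graph $B$. Let $Q$ be obtained from
$B$ by adding twins $w,w'$ along the list
\begin{equation}\label{list}
(r_1,\ldots,r_p,\;c_{2p+1},\;\underbrace{y,\ldots,y}_{p-1}).
\end{equation}
Both $B$ and $Q$ are obstructions, by Lemmas~\ref{Splice}--\ref{Wheel}
and~\ref{LemR}.

\begin{lemma}\label{LemQ}
Let $U$ be a nonempty subset of $V(B)=V(Q)\setminus\{w,w'\}$.
\begin{enumerate}
\item[(a)] If $y\notin U$, then $d_Q(U)\ge4p+1$.
\item[(b)] If $y\in U$, then $d_Q(U)\ge4p-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide the rim into the {\em blocks} $P_i=\{c_{2i-1},c_{2i}\}$ for
$1\le i\le p$, and $P_{p+1}=\{c_{2p+1}\}$. For $i\le p$, let $E_i$ consist
of the edges of $R_i$ and the two edges $r_iw$, $r_iw'$ given by
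\eqref{list}. Let $E_{p+1}=\{c_{2p+1}w,\,c_{2p+1}w'\}$. The edge set of
$Q$ is the disjoint union of the sets $E_i$, the $p+1$ rim bundles that
join consecutive blocks, the spokes, the $2(p-1)$ edges between $y$ and
the twins, and the edge $ww'$.

Let $X$ be the set of rim vertices in $U$. We use three estimates.
\begin{enumerate}
\item[(i)] If $i\le p$, $P_i\cap X=\emptyset$ and $C_i\cap U\ne\emptyset$,
then at least $4p+1$ edges of $E_i$ leave $U$. This follows from
Lemma~\ref{LemR}, because both exceptional sets of that lemma contain
$r_i$ and gain the two edges $r_iw$, $r_iw'$.

\item[(ii)] If $i\le p$ and $|P_i\cap X|=1$, then at least $2p+1$ edges of
$E_i$ leave $U$. This is Lemma~\ref{Twins}(b).

\item[(iii)] If $i\le p+1$ and $P_i\subseteq X$, then at least $2$ edges
of $E_i$ leave $U$. This is clear if $i=p+1$ or $C_i\subseteq U$.
Otherwise apply Lemma~\ref{LemR} to the nonempty set $C_i\setminus U$; all
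edges of $R_i$ leaving this set end in $U$.
\end{enumerate}
Call an index $j$ a {\em break} if exactly one of $c_j,c_{j+1}$ lies in
$X$. A break between two blocks contributes $2p-1$ edges to $d_Q(U)$, and a
break inside a block contributes at least $2p+1$ by (ii). If $X$ is neither
empty nor the whole rim, there are at least two breaks.

(a) If $X=\emptyset$, then $U$ meets some $C_i$, and (i) applies. If $X$ is
the whole rim, then the spokes and (iii) give
$d_Q(U)\ge(2p+1)+2(p+1)=4p+3$.

In the remaining case there are two breaks, and at least one spoke leaves
$U$. If some break lies inside a block, then
\[
d_Q(U)\ge(2p+1)+(2p-1)+1=4p+1.
\]
If not, then $X$ is a nonempty union of blocks, and (iii) gives
\[
d_Q(U)\ge2(2p-1)+1+2=4p+1.
\]

(b) The $2(p-1)$ edges between $y$ and the twins leave $U$, so it suffices
to find $2p+1$ more. If $X=\emptyset$, take the spokes. If $X$ is the whole
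rim, then (iii) provides $2(p+1)$ edges. Otherwise two breaks provide at
least $2(2p-1)\ge2p+1$ edges.
\end{proof}

By \eqref{list}, there is a bundle of size $p-1$ between $w$ and $y$. Let
$Q'$ be $Q$ with this bundle deleted. Since $(p-1)+p=q-2$,
Lemma~\ref{Splice} allows us to replace any bundle of size $p$ in an
obstruction by $Q'$, with terminals $w,y$.

\begin{lemma}\label{LemQ'}
Let $U$ be a nonempty subset of $V(Q')\setminus\{w'\}$. Then
\[
d_{Q'}(U)\ge
\begin{cases}
4p+1 & \text{if $w\notin U$ and $y\notin U$,}\\
p+2  & \text{if $w\in U$ and $y\notin U$,}\\
3p   & \text{if $w\notin U$ and $y\in U$,}\\
2p+1 & \text{if $w\in U$ and $y\in U$.}
\end{cases}
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{LemQ} if $w\notin U$, and Lemma~\ref{Twins}(b) if
$w\in U$. In the second and third cases subtract the $p-1$ deleted edges.
\end{proof}

\section{Obstructions of edge-connectivity $4p+1$}

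The graph $Q$ still has a cut of size $4p$, namely the one around its
twins. In the next graph this cut disappears, and only two vertices of low
degree remain.

Begin with a bundle of size $2p-1$ between two vertices $a_1,a_2$. Add
twins $b_1,b_2$ along the list in which each of $a_1,a_2$ occurs $p$
times. The result is an obstruction on four vertices, by
Lemmas~\ref{Bundle} and~\ref{Twins}(a). For $i=1,2$, replace the bundle of
size $p$ between $a_i$ and $b_i$ by a copy $Q'_i$ of $Q'$, identifying $w$
with $a_i$ and $y$ with $b_i$. Let $H$ be the resulting graph, and let
$s_i$ be the copy of $w'$ in $Q'_i$. The edges of $H$ outside $Q'_1$ and
$Q'_2$ form four bundles:
\begin{equation}\label{plain}
a_1a_2\ \text{of size }2p-1,\qquad b_1b_2\ \text{of size }1,\qquad
a_1b_2\ \text{and}\ a_2b_1\ \text{of size }p .
\end{equation}

\begin{lemma}\label{LemH}
The graph $H$ is an obstruction, and it has the following properties.
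\begin{enumerate}
\item[(a)] If $U\ne\emptyset$ contains neither $s_1$ nor $s_2$, then
$d_H(U)\ge4p+1$.
\item[(b)] If $U$ contains exactly one of $s_1,s_2$, then $d_H(U)\ge2p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two applications of Lemma~\ref{Splice} show that $H$ is an obstruction.

(a) Put $X=U\cap\{a_1,a_2,b_1,b_2\}$. If $X=\emptyset$, then $U$ meets some
$Q'_i$, and the first case of Lemma~\ref{LemQ'} applies. Otherwise, up to
exchanging the indices $1$ and $2$, the set $X$ occurs in the table below.
The two middle columns are lower bounds from Lemma~\ref{LemQ'} for the
numbers of edges of $Q'_1$ and $Q'_2$ that leave $U$. The next column
counts the edges of \eqref{plain} that leave $U$.
\[
\begin{array}{l|cc|c|c}
X & Q'_1 & Q'_2 & \eqref{plain} & \text{total}\\ \hline
\{a_1\}             & p+2  & 0    & 3p-1 & 4p+1\\
\{b_1\}             & 3p   & 0    & p+1  & 4p+1\\
\{a_1,b_1\}         & 2p+1 & 0    & 4p   & 6p+1\\
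\{a_1,a_2\}         & p+2  & p+2  & 2p   & 4p+4\\
\{a_1,b_2\}         & p+2  & 3p   & 2p   & 6p+2\\
\{b_1,b_2\}         & 3p   & 3p   & 2p   & 8p\\
\{a_1,b_1,a_2\}     & 2p+1 & p+2  & p+1  & 4p+4\\
\{a_1,b_1,b_2\}     & 2p+1 & 3p   & 3p-1 & 8p\\
\{a_1,b_1,a_2,b_2\} & 2p+1 & 2p+1 & 0    & 4p+2
\end{array}
\]
Every total is at least $4p+1$.

(b) Say $s_1\in U$. The vertex $s_1$ has degree $2p+1$, which settles the
case $U=\{s_1\}$. In all other cases (a) gives
\[
d_H(U)\ge d_H(U\setminus\{s_1\})-(2p+1)\ge2p. \qedhere
\]
\end{proof}

\medskip
{\sc Proof of Theorem~\ref{Main}.}
\medskip

(a) Take the wheel $W_{4p+1}$ and replace each of its $4p+1$ rim bundles by
a copy of $H$ with terminals $s_1,s_2$. By Lemmas~\ref{Splice}, \ref{Wheel}
and~\ref{LemH}, the resulting graph $G$ is an obstruction.

Let $U$ be a nonempty set of vertices of $G$ that does not contain the hub
of $W_{4p+1}$. Every cut is defined by such a set. Let $X$ be the set of
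rim vertices of $W_{4p+1}$ in $U$. If $X=\emptyset$, then $U$ meets some
copy of $H$ but avoids its terminals, and $d_G(U)\ge4p+1$ by
Lemma~\ref{LemH}(a). If $X$ is the whole rim, then all $4p+1$ spokes leave
$U$. Otherwise $U$ separates the terminals in at least two copies of $H$,
and at least one spoke leaves $U$; Lemma~\ref{LemH}(b) gives
$d_G(U)\ge2p+2p+1$. Hence $G$ is $(4p+1)$-edge-connected.

The graph $B$ has $4p^2+2p+2$ vertices, so $H$ has $2(4p^2+2p+4)$ vertices,
and $G$ has $1+(4p+1)(8p^2+4p+7)$. For $p=2$ this number is $424$.

(b) We first record two facts about identifying the vertices of a set to a
single vertex and deleting the resulting loops. This operation does not
decrease the size of any remaining cut, and it carries a modulo
$q$-orientation to a modulo $q$-orientation.

By (a) we may choose a $(4p+1)$-edge-connected obstruction $G^*$ with as
few vertices as possible. It has no cut vertex. Indeed, suppose that $G^*$
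is the union of two smaller graphs that share exactly one vertex. Each of
them arises from $G^*$ by an identification, so each has a modulo
$q$-orientation by minimality. The union of these is a modulo
$q$-orientation of $G^*$, a contradiction.

Now let $M$ be any $(4p+1)$-edge-connected obstruction without a cut
vertex. For a vertex $v$ of degree $n$, where necessarily $n\ge4p+1$, let
$L_v$ be the graph on $\Z/n\Z$ in which $i$ is adjacent to
$i\pm1,\ldots,i\pm2p$. This graph is simple and $4p$-regular, and it is
$4p$-connected \cite{Harary}. Form $\widetilde M$ by substituting $L_v$ for
each $v$, attaching the $n$ edges at $v$ to distinct vertices of $L_v$.
Then $\widetilde M$ is simple and $(4p+1)$-regular. It is an obstruction,
since identifying the vertices of each $L_v$ returns $M$.

Consider a cut of $\widetilde M$. If it splits no $L_v$, then it is a cut
of $M$. If it splits two of them, then it has at least $8p$ edges. Suppose
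that it splits $L_v$ only. Then it contains at least $4p$ edges of $L_v$.
If the other graphs $L_u$ occur on both sides, the cut contains a further
edge because $M-v$ is connected. If they all lie on one side, then any
vertex of $L_v$ on the opposite side supplies a further edge. Thus
$\widetilde M$ is $(4p+1)$-edge-connected.

In a $(4p+1)$-edge-connected graph a cut vertex has degree at least
$2(4p+1)$, so $\widetilde M$ has none. Starting from $G^*$ and repeating
the substitution, we obtain infinitely many graphs as required.
\hfill$\Box$

\section{Extension of arbitrary graphs}

We now use the existence of one highly connected obstruction to build a
graph that adds edge-connectivity without transmitting anything.

\begin{lemma}\label{Thick}
There is a $(4p+1)$-edge-connected graph $N$ with two terminals such that
$0\notin A(N)$ and $\pm(q-2)\in A(N)$.
\end{lemma}
\begin{proof}
Let $G^*$ be a $(4p+1)$-edge-connected obstruction with the fewest
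vertices, and choose any two of its vertices as terminals. Identifying the
terminals gives a smaller graph, which has a modulo $q$-orientation by
minimality. Orient the edges between the terminals arbitrarily; this gives
an admissible orientation of $G^*$. So $A(G^*)$ is a nonempty set of
nonzero residues.

By Lemma~\ref{Bundle}, each nonzero residue has a unique odd representative
between $-(q-2)$ and $q-2$. Let $m$ be the largest representative of an
element of $A(G^*)$. Since $A(G^*)=-A(G^*)$, we have $m>0$ and
$m\in A(G^*)\subseteq A_m$. Let $N$ be $G^*$ together with a new bundle of
size $q-2-m$ between the terminals. Then
\[
q-2\in A(N)=A(G^*)+A_{q-2-m}\subseteq A_{q-2},
\]
and the lemma follows.
\end{proof}

Define a graph $Z$ with terminals $x,y$ as follows. Take two more vertices
$z,z'$ and the three edges $zz'$, $zy$, $z'y$. Then add one copy of $N$
with terminals $z,x$, and another with terminals $z',x$.

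\begin{lemma}\label{Zero}
We have $A(Z)=\{0\}$. Moreover, $d_Z(U)\ge2$ if $U$ contains exactly one
terminal, and $d_Z(U)\ge4p+1$ if $U$ is nonempty and contains no terminal.
\end{lemma}
\begin{proof}
Take an admissible orientation of $Z$. The copy of $N$ at $z$ transmits a
nonzero residue, represented by an odd integer $m$ with $|m|\le q-2$. The
edges $zz'$ and $zy$ contribute $\pm1$ each at $z$. The sum of these three
numbers is odd and divisible by $q$, so it equals $\pm q$. Hence $zz'$ and
$zy$ both leave $z$ or both enter $z$. The same holds at $z'$. It follows
that one of $zy$, $z'y$ enters $y$ and the other leaves it, so the
orientation transmits $0$.

Conversely, orient $z\to z'$, $z\to y$ and $y\to z'$. By Lemma~\ref{Thick}
the copies of $N$ can be oriented so as to transmit $q-2$ from $z$ and
$-(q-2)$ from $z'$. This orientation of $Z$ is admissible.

There are two edge-disjoint paths from $x$ to $y$, one through $z$ and one
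through $z'$. Finally, a nonempty set that contains no terminal meets a
copy of $N$ and misses the vertex $x$ of that copy, so at least $4p+1$
edges leave it.
\end{proof}

\medskip
{\sc Proof of Theorem~\ref{Extension}.}
\medskip

(a) Let $v_1,\ldots,v_n$ be the vertices of $F$. For each $i<n$, attach to
$F$ a total of $2p+1$ copies of $Z$ with terminals $v_i,v_{i+1}$, and call
the result $G$. The graph $Z$ depends only on $p$, so we have added $O(n)$
vertices and edges.

A cut of $G$ that separates two vertices of $F$ separates some $v_i$ from
$v_{i+1}$, and has at least $2(2p+1)$ edges by Lemma~\ref{Zero}. Any other
cut has a side containing no vertex of $F$, and has at least $4p+1$ edges
by the same lemma. Thus $G$ is $(4p+1)$-edge-connected.

A modulo $q$-orientation of $G$ is admissible on each copy of $Z$. Each
copy then contributes $0$ modulo $q$ at both of its terminals, so the
restriction to $F$ is a modulo $q$-orientation. Conversely, since
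$0\in A(Z)$, every modulo $q$-orientation of $F$ extends to one of $G$.

(b) The problem clearly belongs to NP. MacGillivray and Siggers \cite{MS}
proved that it is NP-complete to decide whether a planar graph has a
homomorphism to the cycle $C_{2p+1}$. By planar duality \cite{Jaeger1}, a
connected plane graph has such a homomorphism if and only if its dual, with
loops deleted, has a modulo $(2p+1)$-orientation. So the problem is NP-hard
for unrestricted graphs $F$, and the construction in (a) is a
polynomial-time reduction to $(4p+1)$-edge-connected graphs.
\hfill$\Box$

\section{Connection with the flow polynomial}

For a graph $F$, let $mF$ be obtained by turning each edge into a bundle of
size $m$. The link between modulo orientations and the flow polynomial is
the following observation of Jaeger \cite{Jaeger2}.

\begin{prop}\label{Link}
$\varphi(F,q)>0$ if and only if $(q-2)F$ has a modulo $q$-orientation.
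\end{prop}
\begin{proof}
Fix a reference orientation of $F$. By Lemma~\ref{Bundle}, the residues
that a bundle of size $q-2$ can transmit are exactly the nonzero ones. The
conditions at the vertices of $(q-2)F$ say that these residues form a flow
on $F$ with values in $\Z/q\Z$.
\end{proof}

The Five-Flow Conjecture reduces to $3$-edge-connected graphs $F$, and for
these the graph $3F$ is $9$-edge-connected. So the conjecture asks for a
modulo $5$-orientation in certain $9$-edge-connected graphs.
Theorem~\ref{Main} shows that edge-connectivity alone cannot provide one. A
proof along these lines has to use more, such as the fact that the edges of
$3F$ come in triples.

\begin{exmp}
For $p=2$ the graph $K$ is $K_8$ with the edges of one triangle doubled.
The stages of the construction are listed below. Each of them is an
obstruction modulo $5$, and all vertices not mentioned in the last column
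have degree $9$.
\[
\begin{array}{c|r|r|l}
\text{graph} & \text{vertices} & \text{edges} &
\text{degrees other than $9$}\\ \hline
K & 8   & 31   & 7,7,7,7,7\\
R & 10  & 40   & 5,5,7\\
B & 22  & 94   & 5,7,7,7\\
Q & 24  & 103  & 5,5,7\\
H & 48  & 212  & 5,5\\
G & 424 & 1917 & 11\ \text{(nine times)}
\end{array}
\]
The graphs $R$ and $Q$ have the same exceptional degrees. The advantage of
$Q$ is that its vertex of degree $7$ is adjacent to the twins, so that
Lemma~\ref{Splice} can be applied at this vertex and one twin.
\end{exmp}

\noindent{\bf Remark.} We do not decide either of Tutte's conjectures. Our
graphs contain single edges, so they are not of the form $3F$, and the
Five-Flow Conjecture remains open. For $p=1$ the graph $K$ is $K_4$; the
twins then leave two of its vertices unrepaired instead of one, and the
construction breaks down. By Kochol's reduction of the Three-Flow
Conjecture to $5$-edge-connected graphs \cite{Kochol2} and by \cite{LTWZ},
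the value $j(1)$ is either $4$ or $6$. In view of
Corollary~\ref{Threshold}, the Three-Flow Conjecture states that $p=1$ is
the unique exception to the formula $j(p)=4p+2$.

\end{document}
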